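\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[shortlabels]{enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Lorentz covariance is necessary for the critical theory of the cubic Dirac equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dirac equations with an arbitrary cubic nonlinearity are considered in spatial dimension $d=2,3$. It is proved that the Cauchy problem is well-posed for small data in the scale-invariant Sobolev space if and only if the nonlinearity is Lorentz covariant. Every other cubic nonlinearity, and every nonlinearity of higher degree, produces norm inflation near every initial datum in $H^s$ for $0<s\le\frac{d+1}{4}$. This range is sharp in the cubic case, and it contains the endpoint $H^1(\R^3)$. For the Kerr and the honeycomb nonlinearity, continuous data of arbitrarily small critical norm are constructed whose solutions blow up in finite time.
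\end{abstract}

\maketitle

\section{Introduction}

We study the Cauchy problem
\begin{equation}\label{eq:cd}
-i\gamma^\mu\p_\mu\psi+m\psi=F(\psi),\qquad \psi(0)=f,
\end{equation}
for a spinor $\psi:\R^{1+d}\to\C^N$. Here $N=2$ if $d=2$, $N=4$ if $d=3$, and $m\in\R$. The Dirac matrices are fixed in Section \ref{sec:setup}, and we write $\overline\psi=\psi^\dagger\gamma^0$ and $\alpha^j=\gamma^0\gamma^j$. A \emph{smooth solution} is a solution with $f\in C_c^\infty$.

The nonlinearity $F$ is a polynomial in the real and imaginary parts of $\psi$. We call it \emph{cubic} if it is homogeneous of degree three. It \emph{conserves the charge} if $\operatorname{Im}\overline\psi F(\psi)=0$, and it is \emph{Lorentz covariant} if
\[
F(S\psi)=SF(\psi)\qquad\text{for all } S=e^{r\,\omega\cdot\alpha},\quad r\in\R,\ \omega\in\mathbb S^{d-1}.
\]
These boosts generate the connected spin group. The Soler nonlinearity $(\overline\psi\psi)\psi$ and the Thirring nonlinearity $(\overline\psi\gamma^\mu\psi)\gamma_\mu\psi$ are covariant. The Kerr nonlinearity, given by
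\begin{equation}\label{eq:kerr}
\gamma^0F(\psi)=\pm|\psi|^2\psi,
\end{equation}
is not. In $d=2$, waves in honeycomb structures \cite{AS} lead to
\begin{equation}\label{eq:honey}
\gamma^0F(\psi)=\begin{pmatrix}(c_1|\psi_1|^2+2c_2|\psi_2|^2)\psi_1\\ (2c_2|\psi_1|^2+c_1|\psi_2|^2)\psi_2\end{pmatrix},\qquad c_1,c_2\in\R,
\end{equation}
which is a multiple of the Soler nonlinearity if $c_1+2c_2=0$. All of these models are Hamiltonian and conserve the charge.

We prove two main results. The first determines the nonlinearities which admit a theory at the critical regularity, see Subsection \ref{subsec:dich}. The second shows that for \eqref{eq:kerr} and \eqref{eq:honey} small critical data can blow up, see Subsection \ref{subsec:blow}.

\subsection{A dichotomy at the critical regularity}\label{subsec:dich}
Two exponents are relevant,
\[
s_d=\frac{d-1}{2},\qquad s_*=\frac{d+1}{4}.
\]
The first is the scale-invariant regularity of the cubic equation. The second is the regularity at which a free wave can have unit amplitude along a light ray. They agree if $d=3$.

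For $s>s_*$, Strichartz estimates give local well-posedness in $H^s$ for every cubic $F$. In $d=3$ this is due to Escobedo and Vega \cite{EV}, and small data are global by work of Machihara, Nakanishi and Ozawa \cite{MNO}. The endpoint $H^1(\R^3)$ was reached under an additional angular regularity assumption by Machihara, Nakamura, Nakanishi and Ozawa \cite{MNNO}.

The results for general data at or below $s_*$ use a null structure. Pecher \cite{Pecher} treated the Soler model for $d=2$ and $s>\frac12$. Global well-posedness and scattering for small data at $s=s_d$ were proved by Bejenaru and Herr \cite{BH3,BH2} for $m\ne0$, and by Bournaveas and Candy \cite{BC} for $m=0$. Candy and Herr \cite{CH} gave a proof which is uniform in the mass and covers a class of covariant nonlinearities, and they deduced the massless and the non-relativistic limit. Large solutions of the Soler model in the non-relativistic regime were recently constructed by Candy, Herr and Nakanishi \cite{CHN}.

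These works leave open which cubic nonlinearities admit a critical theory, and in particular whether any structure is needed in $H^1(\R^3)$. Our first theorem answers this. We write $\psi^c=i\gamma^2\psi^*$ for the charge conjugate, where $*$ is complex conjugation.

\begin{theorem}\label{thm:dich}
Let $d\in\{2,3\}$, $m\in\R$, and let $F$ be cubic. Let $\mathcal H=H^{s_d}$ if $m\neq0$ and $\mathcal H=\dot H^{s_d}$ if $m=0$. The following are equivalent.
\begin{enumerate}[(i)]
\item $F$ is Lorentz covariant.
\item $F$ is a linear combination of terms $(\overline\psi A_1\psi)A_2\psi$ and $(\overline\psi A_1\psi)A_2\psi^c$, where $A_1,A_2\in\{I,\gamma^5\}$ if $d=3$ and $A_1=A_2=I$ if $d=2$.
\item There is $\delta>0$ such that all smooth solutions with $\|f\|_{\mathcal H}<\delta$ are global, and the flow map extends to a Lipschitz map from the $\delta$-ball of $\mathcal H$ to $C_b(\R,\mathcal H)$ whose values are scattering solutions.
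\item There are $\delta,T,C>0$ such that every smooth solution with $\|f\|_{\mathcal H}<\delta$ satisfies $\|\psi(t)\|_{\mathcal H}\le C$ at all times $|t|\le T$ at which it exists.
\end{enumerate}
\end{theorem}

Among gauge invariant nonlinearities, (ii) is exactly the class of \cite[Remark 1.2]{CH}, which therefore cannot be enlarged. The implication (ii)$\Rightarrow$(iii) is a direct consequence of \cite{CH}. The new implication (iv)$\Rightarrow$(i) is a special case of the next result.

\begin{theorem}[Norm inflation]\label{thm:infl}
Let $d\in\{2,3\}$, $m\in\R$ and $0<s\le s_*$. Let $F\neq 0$ be a polynomial without terms of degree less than three, and suppose that $F$ is not a Lorentz covariant cubic. Then for every $f\in C_c^\infty$ and $\eps>0$ there are a time $0<|T|<\eps$ and a smooth solution $\psi$ on the interval between $0$ and $T$ such that
\[
\|\psi(0)-f\|_{H^s}<\eps,\qquad \|\psi(T)\|_{\dot H^s}>\eps^{-1}.
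\]
If $F$ is cubic and conserves the charge, then the sign of $T$ can be prescribed.
\end{theorem}

Thus the flow map is unbounded on every ball of $H^s$ and on every time interval $[-T,T]$. This identifies the exact range of well-posedness.

\begin{corollary}\label{cor:range}
Let $F$ be as in Theorem \ref{thm:infl}, of degree three if $d=3$ and of degree at most five if $d=2$. Let $s>0$. Then \eqref{eq:cd} is locally well-posed in $H^s$ if and only if $s>s_*$.
\end{corollary}

\begin{remark}\leavevmode
\begin{enumerate}[(i)]
\item The angular regularity in \cite{MNNO} cannot be dropped for any cubic nonlinearity which is not covariant. In $d=2$, every perturbation of the Soler model by a non-covariant cubic term raises the threshold from $\frac12$ to $\frac34$.
\item Covariance helps only in degree three. For example, the quintic Soler model $F=(\overline\psi\psi)^2\psi$ in $d=2$ is ill-posed in its scale-invariant space $H^{3/4}$.
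\end{enumerate}
\end{remark}

\subsection{Blow-up from small data}\label{subsec:blow}
Let $\A$ be the Wiener algebra, that is, the space of functions with integrable Fourier transform. The problem \eqref{eq:cd} is locally well-posed in $H^s\cap\A$, and the free flow preserves both norms. For $\omega\in\mathbb S^{d-1}$ let $\pi_\pm=\frac12(I\pm\omega\cdot\alpha)$, and let $V_\pm$ be the range of $\pi_\pm$.

\begin{theorem}[Blow-up]\label{thm:blow}
Let $d\in\{2,3\}$, $m\in\R$ and $0<s\le s_*$. Let $F$ be cubic and conserve the charge. Suppose that for some $\omega$
\begin{equation}\label{eq:nondeg}
\pi_+\gamma^0F(z)\neq0\qquad\text{for all }z\in V_+\setminus\{0\}.
\end{equation}
Then for every $\eps>0$ there are $T\in(0,\eps)$ and a compactly supported $f\in H^s\cap\A$ with $\|f\|_{H^s}\le\eps$, such that the solution belongs to $C([0,T),H^s\cap\A)$ and
\[
\limsup_{t\to T}\|\psi(t)\|_{H^s}=\infty,\qquad \limsup_{t\to T}\,(T-t)^{1/2}\|\psi(t)\|_{L^\infty}>0.
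\]
\end{theorem}

Condition \eqref{eq:nondeg} holds for both signs in \eqref{eq:kerr}. For \eqref{eq:honey} we have $\gamma^0F(z)=\frac12(c_1+2c_2)|z|^2z$ on $V_+$. So within this family, small data in $H^{1/2}(\R^2)$ scatter if $c_1+2c_2=0$, and can blow up otherwise.

\begin{remark}
The data in Theorem \ref{thm:blow} are continuous, but we do not obtain smooth ones. Our results also do not address large data for the covariant models, the problem raised in \cite[Remark 1.3]{CH}.
\end{remark}

\subsection{Key ideas and novelties}
Klainerman and Machedon \cite{KM} observed that the endpoint Strichartz estimate in $d=3$ fails, because waves of many frequencies can add up along one light ray. Lindblad \cite{L1,L2} turned this concentration into ill-posedness for quadratic wave equations, and Liu and Wang \cite{LW} treated further powers. For Dirac equations without gauge invariance, see D'Ancona and Okamoto \cite{DO}. These nonlinear counterexamples rely on a sign of the nonlinearity, which is not available when the charge is conserved. We use the same concentration, but no sign.

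The main step is a steering result, Proposition \ref{prop:steer}. It changes the values of a \emph{nonlinear} solution along a light ray by a large, prescribed amount, at an arbitrarily small cost in $H^{s_*}$. We add $n$ pulses of amplitude $1/n$, one after the other, at rapidly increasing frequencies. Each pulse is described by short pulse geometric optics in the sense of Alterman and Rauch \cite{AR}, for which we use the Wiener algebra as in \cite{JMR}. In the limit a pulse sees only the values of the previous solution on the ray, so that its rough behaviour elsewhere plays no role. The $n$ steps form an Euler scheme for an equation for these values, while the total cost is $O(n^{-1/2})$ by orthogonality.

A second wave of much higher frequency is amplified along the ray by the linearised flow of an ordinary differential equation. Growth through an ODE is also the mechanism of Christ, Colliander and Tao \cite{CCT} below the scaling regularity. To cover all nonlinearities, we observe that no nonzero homogeneous vector field of degree at least two has a uniformly Lipschitz flow. Hence well-posedness forces the ODE to be affine on every ray, and a short algebraic argument shows that this is Lorentz covariance.

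For Theorem \ref{thm:blow} we iterate. The amplification accumulated up to a given time reduces the size in $\A$ of the pulses needed for the next stage, and the resulting series converges.

\subsection{Outline of the paper}
Section \ref{sec:setup} fixes notation. Section \ref{sec:null} relates the null condition to Lorentz covariance. Section \ref{sec:high} contains the amplification and the steering results. Theorems \ref{thm:dich} and \ref{thm:infl} and Corollary \ref{cor:range} are proved in Section \ref{sec:proofs}, and Theorem \ref{thm:blow} in Section \ref{sec:blow}.

\section{Setup}\label{sec:setup}

\subsection{Dirac equation}
Let $\sigma^j$ be the Pauli matrices. If $d=2$ we take $\gamma^0=\sigma^3$, $\gamma^1=i\sigma^2$, $\gamma^2=-i\sigma^1$. If $d=3$ we take
\[
\gamma^0=\begin{pmatrix}I&0\\0&-I\end{pmatrix},\qquad\gamma^j=\begin{pmatrix}0&\sigma^j\\-\sigma^j&0\end{pmatrix},\qquad\gamma^5=i\gamma^0\gamma^1\gamma^2\gamma^3.
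\]
The matrices $\gamma^0,\alpha^1,\dots,\alpha^d$ are Hermitian, have square $I$, and anticommute. In both dimensions $\gamma^2$ is imaginary and the other $\gamma^\mu$ are real. Hence $\psi\mapsto\psi^c$ is an antilinear isometric involution which commutes with each $i\gamma^\mu$, and so with each $\alpha^j$.

We write \eqref{eq:cd} as
\begin{equation}\label{eq:G}
\p_t\psi+\alpha\cdot\nabla\psi=G(\psi),\qquad G(\psi)=i\gamma^0\big(F(\psi)-m\psi\big).
\end{equation}
The derivative $DG(\psi)$ is a real-linear map. We use the inner product $\operatorname{Re}z^\dagger w$ on $\C^N$.

\subsection{The Wiener algebra}
For $f(x)=\int e^{ix\cdot\xi}\widehat f(\xi)\,d\xi$ let $\|f\|_\A=\|\widehat f\|_{L^1}$. This norm controls $\|f\|_{L^\infty}$, is invariant under invertible affine changes of variables, and is preserved by $e^{-t\alpha\cdot\nabla}$. Since $\A$ is an algebra closed under conjugation, $G$ is Lipschitz on its bounded sets.

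The contraction principle and Gronwall's inequality therefore give the following standard facts. Each $f\in\A$ has a unique maximal solution, which is continuous with values in $\A$. On a compact interval of existence, the solution depends on $f$ in a locally Lipschitz way. Regularity in $H^s$, $s\ge0$, and compact support persist. Two solutions on a compact interval $I\ni0$ satisfy
\begin{equation}\label{eq:L2}
\sup_I\|\psi-\varphi\|_{L^2}\le C\|\psi(0)-\varphi(0)\|_{L^2},
\end{equation}
where $C$ depends only on $G$, $I$ and their $L^\infty$ norms.

\subsection{Traces on a light ray}
Once a direction $\omega$ is fixed, we rotate the spatial coordinates so that $\omega=e_1$, and write $x=(x_1,x')$. This preserves the anticommutation relations. In particular,
\begin{equation}\label{eq:off}
\pi_+\alpha^j\pi_+=0\quad(j\ge2),\qquad\pi_+\gamma^0\pi_+=0.
\end{equation}
The \emph{trace} of a solution is $\psi_\ell(t)=\psi(t,te_1)$. For $Z\in C(I,\C^N)$ we define real-linear maps $M_Z(t):V_+\to V_+$ by
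\begin{equation}\label{eq:M}
\p_tM_Z(t)=\pi_+DG(Z(t))M_Z(t),\qquad M_Z(0)=I.
\end{equation}
The map $Z\mapsto M_Z$ is Lipschitz on bounded sets in the uniform norm. By \eqref{eq:off}, it does not depend on $m$.

\section{The null condition and Lorentz covariance}\label{sec:null}

The condition which decides well-posedness is the following.
\begin{equation}\label{eq:N}\tag{N}
\text{For all }\omega\in\mathbb S^{d-1}\text{ and }\zeta\in V_-,\text{ the map }V_+\ni z\mapsto\pi_+G(z+\zeta)\text{ is affine.}
\end{equation}

\begin{lemma}\label{lem:null}
Let $F$ be a polynomial without terms of degree less than three. Then \eqref{eq:N} holds if and only if $F$ is cubic and Lorentz covariant.
\end{lemma}

\begin{proof}
By scaling $z+\zeta$, condition \eqref{eq:N} holds for $G$ if and only if it holds for each homogeneous part. The mass term is linear. So let $G_k$ be the part of degree $k\ge3$, regarded as a symmetric real multilinear map, and put
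\[
Q(\chi;a_1,\dots,a_k)=\operatorname{Re}\chi^\dagger G_k(a_1,\dots,a_k).
\]
Let $Q^\pm_j$ be the restriction of $Q$ to $\chi\in V_\pm$, $a_1,\dots,a_j\in V_+$ and $a_{j+1},\dots,a_k\in V_-$. Then \eqref{eq:N} says that $Q_j^+=0$ for all $j\ge2$ and all $\omega$. Assume this. Replacing $\omega$ by $-\omega$ gives $Q_j^-=0$ for $j\le k-2$.

Let $e$ be a unit vector orthogonal to $\omega$, and let $R=(e\cdot\alpha)(\omega\cdot\alpha)$. Then $R$ exchanges $V_+$ and $V_-$ bijectively, and
\[
e^{\theta R}(\omega\cdot\alpha)e^{-\theta R}=(\omega\cos2\theta+e\sin2\theta)\cdot\alpha.
\]
Thus $e^{\theta R}$ maps $V_\pm$ onto the corresponding spaces for a rotated direction. For $j\ge3$ and arguments as in $Q^+_j$, we therefore have
\[
Q(e^{\theta R}\chi;e^{\theta R}a_1,\dots,e^{\theta R}a_k)=0\qquad\text{for all }\theta.
\]
Differentiate at $\theta=0$. The terms in which $R$ falls on some $a_i$ are values of $Q^+_{j\pm1}$, and vanish. Hence $Q^-_j=0$ for $j\ge3$.

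If $k\ge4$, then all $Q_j^-$ vanish for all $\omega$, and so $G_k=0$. If $k=3$, then only $Q_2^-$ and, by symmetry, $Q_1^+$ can be nonzero. In these two forms exactly two of the four arguments lie in $V_+$. Since $S=e^{r\omega\cdot\alpha}$ acts on $V_\pm$ as $e^{\pm r}$, this is equivalent to the invariance of $Q$ under $S$. Conversely, invariance gives $Q^+_2=Q^+_3=0$, which is \eqref{eq:N}. Finally, invariance of $Q$ means $SG_3(S\psi)=G_3(\psi)$. As $S\gamma^0=\gamma^0S^{-1}$, this is the covariance of $F$.
\end{proof}

\begin{lemma}\label{lem:list}
Statements (i) and (ii) of Theorem \ref{thm:dich} are equivalent.
\end{lemma}

\begin{proof}
The boosts $S$ preserve $\overline\varphi\psi$, and commute with $\gamma^5$ and with charge conjugation. So (ii) implies (i).

Assume (i). There is a unique holomorphic cubic polynomial $P$ with $F(\psi)=P(\psi,\psi^c)$, and by uniqueness $P(S\psi,S\varphi)=SP(\psi,\varphi)$. The form $[\varphi,\psi]=\overline{\varphi^c}\psi$ is complex bilinear, nondegenerate and invariant. Hence the polynomial $[\chi,P(\psi,\varphi)]$ is invariant under the complexified spin group.

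For $d=2$ this group is $SL_2(\C)$. For $d=3$ it is $SL_2(\C)\times SL_2(\C)$, acting on the two eigenspaces of $\gamma^5$. By the first fundamental theorem of invariant theory \cite{Weyl}, the invariants are polynomials in the determinants of pairs of vectors from the same copy of $\C^2$. These determinants are antisymmetric, and span the same space as the forms $[\,\cdot\,,A\,\cdot\,]$ with $A$ as in (ii). Therefore $[\chi,P(\psi,\varphi)]$ is a linear combination of the terms
\[
[\varphi,A_1\psi][\chi,A_2\psi]\qquad\text{and}\qquad[\varphi,A_1\psi][\chi,A_2\varphi].
\]
Setting $\varphi=\psi^c$ gives (ii).
\end{proof}

\section{High frequency perturbations}\label{sec:high}

In this section $G$ is any polynomial with $G(0)=0$, the set $I$ is a compact interval containing $0$, and $\psi$ is a smooth solution of \eqref{eq:G} on $I$. All perturbations of the data will be supported in the unit ball.

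\subsection{Amplification}
We first show by a WKB argument that $M_{\psi_\ell}$ measures the growth of oscillatory perturbations.

\begin{lemma}\label{lem:amp}
Let $T\in I$, $0<s\le s_*$ and $\eps>0$. For large $\Lambda$ there are smooth solutions $\psi^\Lambda$ on $I$ such that $\psi^\Lambda\to\psi$ in $C(I,\A\cap L^2)$ as $\Lambda\to\infty$, and
\[
\|\psi^\Lambda(0)-\psi(0)\|_{H^s}\le\eps,\qquad\|\psi^\Lambda(T)\|_{\dot H^s}\ge\frac\eps3\|M_{\psi_\ell}(T)\|.
\]
\end{lemma}

\begin{proof}
Choose a unit vector $a_0\in V_+$ on which $M_{\psi_\ell}(T)$ attains its norm, and a real $\chi\in C_c^\infty$ with $\|\chi\|_{L^2}=\eps$. Let $a:I\times\R^d\to V_+$ solve
\[
(\p_t+\p_1)a=\pi_+DG(\psi)a,\qquad a(0)=\chi a_0.
\]
If the support of $\chi$ is close enough to the origin, then by continuity $\|a(T)\|_{L^2}\ge\frac\eps2\|M_{\psi_\ell}(T)\|$.

Let $\phi=\Lambda(x_1-t)$ and $L=\p_t+\alpha\cdot\nabla-DG(\psi)$. By \eqref{eq:off}, the function $a_1=\frac12La$ takes values in $V_-$. Since $\alpha^1-I$ equals $0$ on $V_+$ and $-2$ on $V_-$,
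\begin{equation}\label{eq:wkb}
L\big(a\cos\phi+\Lambda^{-1}a_1\sin\phi\big)=\Lambda^{-1}(La_1)\sin\phi.
\end{equation}

Let $\psi^\Lambda$ have data $\psi(0)+\Lambda^{-s}\chi a_0\cos(\Lambda x_1)$. The perturbation is $O(\Lambda^{-s})$ in $\A\cap L^2$, and its $H^s$ norm tends to $\eps/\sqrt2$. So for large $\Lambda$ the solution exists on $I$, and $w=\psi^\Lambda-\psi$ is $O(\Lambda^{-s})$ in $C(I,\A\cap L^2)$. We have $|Lw|\lesssim|w|^2$. By \eqref{eq:wkb} and the $L^2$ energy inequality for $L$,
\[
\sup_I\|\Lambda^sw-a\cos\phi\|_{L^2}\lesssim\Lambda^{-s}+\Lambda^{-1}.
\]

Let $h$ be the function $a\cos\phi$ at time $T$. As $\psi(T)$ and $a(T)$ belong to $C_c^\infty$ and $s<\frac d2$,
\[
\Lambda^s\langle\psi^\Lambda(T),h\rangle_{L^2}\to\tfrac12\|a(T)\|_{L^2}^2,\qquad\Lambda^s\|h\|_{\dot H^{-s}}\to\tfrac1{\sqrt2}\|a(T)\|_{L^2}.
\]
Hence $\liminf\|\psi^\Lambda(T)\|_{\dot H^s}\ge\|a(T)\|_{L^2}/\sqrt2$. The claim follows because $2\sqrt2<3$.
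\end{proof}

\subsection{One pulse}
Let $E(t)$ be the Fourier multiplier with symbol $e^{-it\Omega(\eta)}$, where
\[
\Omega(\eta)=\frac{|\eta'|^2}{2\eta_1}.
\]
It is an isometry of $\A$. Since $\Omega$ is odd, it maps real functions to real functions. For $Z\in C(I,\C^N)$ and $p:\R^d\to V_+$, consider the profile equation
\begin{equation}\label{eq:profile}
U(t)=E(t)p+\int_0^tE(t-t')\,\pi_+\big[G(Z+U)-G(Z)\big](t')\,dt'.
\end{equation}

\begin{lemma}\label{lem:pulse}
Let $p\in C_c^\infty(\R^d,V_+)$, and suppose that \eqref{eq:profile} with $Z=\psi_\ell$ has a solution $U\in C(I,\A)$. Then for large $\lambda$ the solution $\psi^\lambda$ with data $\psi(0)+p(\lambda x_1,\lambda^{1/2}x')$ exists on $I$, and
\[
\psi^\lambda(t,x)=\psi(t,x)+W^\lambda\big(t,\lambda(x_1-t),\lambda^{1/2}x'\big),\qquad W^\lambda\to U\ \text{ in }C(I,\A).
\]
\end{lemma}

\begin{proof}
Let $\psi_\lambda(t,y)=\psi(t,t+\lambda^{-1}y_1,\lambda^{-1/2}y')$. The equation for $W^\lambda$ is
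\begin{equation}\label{eq:W}
W(t)=E_\lambda(t)p+\int_0^tE_\lambda(t-t')\big[G(\psi_\lambda+W)-G(\psi_\lambda)\big](t')\,dt',
\end{equation}
where $E_\lambda(t)$ has the unitary symbol $e^{-it(\alpha\cdot\xi-\xi_1)}$ with $\xi=(\lambda\eta_1,\lambda^{1/2}\eta')$. Since $\|\psi_\lambda(t)\|_\A=\|\psi(t)\|_\A$, the nonlinearity in \eqref{eq:W} is Lipschitz on bounded subsets of $\A$, uniformly in $\lambda$. By Gronwall's inequality and continuation, it suffices to show that $U$ satisfies \eqref{eq:W} up to an error which tends to zero in $C(I,\A)$.

For $q,u\in\A$, the continuity of translations in $L^1$ gives
\[
\big\|\big(q(\lambda^{-1}y_1,\lambda^{-1/2}y')-q(0)\big)u\big\|_\A\le\int|\widehat q(\xi)|\,\big\|\widehat u\big(\cdot-(\lambda^{-1}\xi_1,\lambda^{-1/2}\xi')\big)-\widehat u\big\|_{L^1}\,d\xi\to0.
\]
Every monomial of $G(\psi_\lambda+U)-G(\psi_\lambda)$ contains a component of $U$ or of its conjugate. Hence this function converges in $L^1(I,\A)$ to $H=G(\psi_\ell+U)-G(\psi_\ell)$.

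Now fix $\eta$ with $\eta_1\ne0$, and let $\rho=|\xi|\operatorname{sgn}\eta_1$. The symbol of $E_\lambda(t)$ equals
\[
e^{-it(\rho-\xi_1)}\,\tfrac12\Big(I+\frac{\alpha\cdot\xi}{\rho}\Big)+e^{it(\rho+\xi_1)}\,\tfrac12\Big(I-\frac{\alpha\cdot\xi}{\rho}\Big).
\]
As $\lambda\to\infty$, the two projections tend to $\pi_+$ and $\pi_-$, while $\rho-\xi_1\to\Omega(\eta)$ and $|\rho+\xi_1|\to\infty$. Since $p=\pi_+p$, dominated convergence in $\eta$ gives $E_\lambda(t)p\to E(t)p$ in $C(I,\A)$. In the Duhamel integral of $H$, the second term of the symbol contributes $o(1)$ for almost every $\eta$, uniformly in $t$, by the Riemann--Lebesgue lemma in $t'$. Dominated convergence again yields
\[
\int_0^tE_\lambda(t-t')H\,dt'\to\int_0^tE(t-t')\pi_+H\,dt'\qquad\text{in }C(I,\A).\qedhere
\]
\end{proof}

\subsection{Steering the trace}
Given a real $\beta\in C_c^\infty(\R)$ and $a\in V_+$, we consider the following ordinary differential equation in the Banach space $C(I,\C^N)$:
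\begin{equation}\label{eq:steer}
\p_\sigma Z_\sigma(t)=\beta(t)M_{Z_\sigma}(t)a.
\end{equation}

\begin{proposition}\label{prop:steer}
Suppose that \eqref{eq:steer} has a solution for $0\le\sigma\le1$ with $Z_0=\psi_\ell$. Then for every $\eps>0$ there is a smooth solution $\widetilde\psi$ on $I$ such that
\[
\|\widetilde\psi(0)-\psi(0)\|_{H^{s_*}}+\sup_I\|\widetilde\psi-\psi\|_{L^2}+\sup_I|\widetilde\psi_\ell-Z_1|\le\eps
\]
and, for all $t\in I$,
\begin{equation}\label{eq:Acost}
\|\widetilde\psi(t)-\psi(t)\|_\A\le\|\beta\|_\A\sup_{0\le\sigma\le1}|M_{Z_\sigma}(t)a|+\eps.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the shape of the pulses.} Write $\beta(t)=\int e^{-it\nu}\check\beta(\nu)\,d\nu$. In polar coordinates for $\eta'$, one sees that for a suitable $c>0$ the map $\Omega$ pushes the measure
\[
w(\eta)\,d\eta=c\,|\eta'|^{3-d}\mathbf 1_{\{1<|\eta_1|<2\}}\,d\eta
\]
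forward to Lebesgue measure on $\R$. Define $b_0$ by $\widehat{b_0}=w\cdot(\check\beta\circ\Omega)$. Then $b_0$ is real, $\|b_0\|_\A=\|\beta\|_\A$, and $(E(t)b_0)(0)=\beta(t)$. Given $0<\kappa<1$, choose a real $b\in C_c^\infty$ with $\|b-b_0\|_\A\le\kappa$, so that
\begin{equation}\label{eq:b}
\|b\|_\A\le\|\beta\|_\A+\kappa,\qquad|(E(t)b)(0)-\beta(t)|\le\kappa.
\end{equation}

\emph{Step 2: the profile of a small pulse.} Let $R=1+\sup_{\sigma,t}|Z_\sigma(t)|$. In the rest of the proof, $C$ and the implicit constants depend only on $G$, $I$, $R$, $a$ and $\|\beta\|_\A$.

Let $\sup_I|Z|\le R$ and $p=n^{-1}ba$. The linearisation of \eqref{eq:profile} is solved by $n^{-1}(E(t)b)M_Z(t)a$, because $E(t)b$ is a real scalar function. Hence for $n\ge C$, Gronwall's inequality shows that \eqref{eq:profile} has a solution on $I$, and that
\begin{equation}\label{eq:U}
U(t)=n^{-1}(E(t)b)\,M_Z(t)a+O(n^{-2})\qquad\text{in }\A.
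\end{equation}

\emph{Step 3: the Euler scheme.} Starting from $\psi^0=\psi$, we define smooth solutions $\psi^1,\dots,\psi^n$ on $I$. Put
\[
e_k=\sup_I|\psi^k_\ell-Z_{k/n}|,
\]
so that $e_0=0$. If $e_k\le1$, then Step 2 applies with $Z=\psi^k_\ell$. Let $\psi^{k+1}$ be obtained from $\psi^k$ by Lemma \ref{lem:pulse}, with $p=n^{-1}ba$ and with $\lambda$ so large that $\sup_I\|W^\lambda-U\|_\A\le n^{-2}$. Evaluating at $y=0$ and using \eqref{eq:b} and \eqref{eq:U}, we find
\[
\psi^{k+1}_\ell=\psi^k_\ell+n^{-1}\beta M_{\psi^k_\ell}a+O(\kappa n^{-1}+n^{-2}).
\]
On the other hand, \eqref{eq:steer} gives $Z_{(k+1)/n}=Z_{k/n}+n^{-1}\beta M_{Z_{k/n}}a+O(n^{-2})$. Therefore
\[
e_{k+1}\le(1+Cn^{-1})e_k+Cn^{-1}(\kappa+n^{-1}).
\]
If $\kappa$ is small and $n$ is large, the induction continues up to $k=n$, and $e_k\le C(\kappa+n^{-1})$ for all $k$. By \eqref{eq:b} and \eqref{eq:U} we also have
\[
\|\psi^{k+1}(t)-\psi^k(t)\|_\A\le n^{-1}\|\beta\|_\A|M_{Z_{k/n}}(t)a|+Cn^{-1}(\kappa+n^{-1}).
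\]

\emph{Step 4: the cost.} Since $2s_*=1+\frac{d-1}2$, the function $b^\lambda(x)=b(\lambda x_1,\lambda^{1/2}x')$ satisfies $\|b^\lambda\|_{H^{s_*}}\le\|b\|_{H^{s_*}}$ for $\lambda\ge1$. Moreover $b^\lambda\to0$ in $L^2$ as $\lambda\to\infty$, so its $H^{s_*}$ inner product with a fixed function in $C_c^\infty$ tends to zero. Increasing $\lambda$ at each step, we can thus arrange that
\[
\|\psi^{k+1}(0)-\psi(0)\|_{H^{s_*}}^2\le\|\psi^k(0)-\psi(0)\|_{H^{s_*}}^2+n^{-2}\big(|a|^2\|b\|_{H^{s_*}}^2+1\big).
\]
The solutions $\psi^\lambda$ of Lemma \ref{lem:pulse} are bounded in $C(I,\A)$. So by \eqref{eq:L2} we can also arrange that $\sup_I\|\psi^{k+1}-\psi^k\|_{L^2}\le n^{-2}$.

Now sum over $k$. Choosing first $\kappa$ small, which fixes $b$, and then $n$ large, we see that $\widetilde\psi=\psi^n$ has all the required properties.
\end{proof}

\section{Proof of Theorems \ref{thm:dich} and \ref{thm:infl}}\label{sec:proofs}

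Let $g$ be a polynomial vector field on a Euclidean space which is homogeneous of degree $j\ge2$, and let $\Phi_\tau$ be its flow. Then
\begin{equation}\label{eq:scal}
\Phi_\tau(\sigma v)=\sigma\Phi_{\sigma^{j-1}\tau}(v),\qquad D\Phi_\tau(v)v=\Phi_\tau(v)+(j-1)\tau\,g(\Phi_\tau(v)).
\end{equation}
The second identity is the derivative of the first at $\sigma=1$. The first shows that if $\Phi_\tau(v)$ exists, then so does $\Phi_\tau(\sigma v)$ for $0\le\sigma\le1$.

\begin{lemma}\label{lem:ode}
If $g\neq0$, then $D\Phi_\tau(v)$ is unbounded on the domain of the flow. If $j$ is even, or if the flow preserves the norm, then it is unbounded both for $\tau>0$ and for $\tau<0$.
\end{lemma}

\begin{proof}
Suppose that $\|D\Phi_\tau(v)\|\le C$ on the domain. Integrating along the segment from $0$ to $v$ gives $|\Phi_\tau(v)|\le C|v|$, so the flow is global. By \eqref{eq:scal}, $|\tau||g(\Phi_\tau(v))|\le2C|v|$. Taking $v=\Phi_{-\tau}(w)$ yields $|\tau||g(w)|\le2C^2|w|$ for all $\tau$ and $w$. Hence $g=0$.

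If the flow preserves the norm, then $|\Phi_{-\tau}(w)|=|w|$, and the argument needs only one sign of $\tau$. If $j$ is even, then $\Phi_{-\tau}(v)=-\Phi_\tau(-v)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:infl}]
By Lemma \ref{lem:null} there is a direction, which we take to be $e_1$, for which the polynomial $\pi_+G(z+\zeta)$ on $V_+\times V_-$ has degree $j\ge2$ in $z$. Let $g(z,\zeta)$ be its part of degree $j$ in $z$. The set of $\zeta$ with $g(\cdot,\zeta)\equiv0$ is nowhere dense. After changing $f$ by a function in $C_c^\infty$ of $H^s$ norm less than $\eps/3$, we may assume that
\[
g_0:=g\big(\cdot,\pi_-f(0)\big)\neq0.
\]
Let $\Phi$ be the flow of $g_0$. By Lemma \ref{lem:ode} there are $\tau_0\neq0$ and $v_0\in V_+$ with $\|D\Phi_{\tau_0}(v_0)\|>9\eps^{-2}$.

If $F$ is cubic and conserves the charge, then either $j=2$, or $j=3$ and $g_0(z)=i\pi_+\gamma^0F(z)$ is orthogonal to $z$. In both cases the sign of $\tau_0$ can be prescribed.

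Let $\varphi$ be the smooth solution with data $f$, defined near $t=0$, and put
\[
\zeta(t)=\pi_-\varphi_\ell(t),\qquad h(t)=\p_t\pi_+\varphi_\ell(t)-\pi_+G(\varphi_\ell(t)).
\]
For a large parameter $L$ and $0\le\sigma\le1$, let $z_\sigma$ solve
\begin{equation}\label{eq:z}
\p_tz_\sigma=\pi_+G(z_\sigma+\zeta(t))+h(t),\qquad z_\sigma(0)=\pi_+f(0)+\sigma Lv_0.
\end{equation}
Set $z_\sigma(t)=Lv_\sigma(L^{j-1}t)$. As $L\to\infty$, the right-hand side of the equation for $v_\sigma$ converges to $g_0$, locally uniformly and together with its $v$-derivative, and $v_\sigma(0)\to\sigma v_0$. All the trajectories $\Phi_\tau(\sigma v_0)$ exist up to time $\tau_0$.

Let $T=\tau_0L^{1-j}$, and let $I$ be the interval between $0$ and $T$. For large $L$ we conclude that $|T|<\eps$ and that every $z_\sigma$ exists on $I$. Moreover, with $Z_\sigma=z_\sigma+\zeta$,
\[
M_{Z_1}(T)\to D\Phi_{\tau_0}(v_0)\qquad\text{as }L\to\infty.
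\]
Fix $L$ so large that $\|M_{Z_1}(T)\|>9\eps^{-2}$.

We have $Z_0=\varphi_\ell$. Differentiating \eqref{eq:z} in $\sigma$ shows that $Z_\sigma$ solves \eqref{eq:steer} with $a=Lv_0$ and any $\beta$ which equals $1$ on $I$. Proposition \ref{prop:steer} and the continuity of $Z\mapsto M_Z$ give a smooth solution $\widetilde\psi$ on $I$ with
\[
\|\widetilde\psi(0)-f\|_{H^s}<\eps/3,\qquad\|M_{\widetilde\psi_\ell}(T)\|>9\eps^{-2}.
\]
Lemma \ref{lem:amp}, applied to $\widetilde\psi$ with $\eps/3$ in place of $\eps$, yields the required solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dich}]
The equivalence of (i) and (ii) is Lemma \ref{lem:list}. Clearly (iii) implies (iv). Theorem \ref{thm:infl} with $f=0$ and $s=s_d$ shows that (iv) implies (i).

For (ii)$\Rightarrow$(iii) we use the trilinear estimate of Candy and Herr. Let $\mathcal U_m(t)$ be the free Dirac propagator. Let $X^s$ be their space $S^{s,0}_m$, with norm
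\[
\|\psi\|_{X^s}=\big\|(m^2-\Delta)^{s/2}\,\mathcal U_m(-t)\psi\big\|_{\ell^2U^a},
\]
where $\ell^2U^a$ is the dyadic square sum of the atomic space $U^a$, and $a<2$ is fixed and close to $2$. By \cite[Theorem 6.1 and Remark 2.1]{CH}, if $s\ge s_d$ and $A_1,A_2$ commute with all $\alpha^j$, then
\[
\Big\|\mathbf 1_{t\ge0}\int_0^t\mathcal U_m(t-t')\gamma^0(\overline\psi_1A_1\psi_2)A_2\psi_3\,dt'\Big\|_{X^s}\lesssim\sum_{j=1}^3\|\psi_j\|_{X^s}\prod_{k\ne j}\|\psi_k\|_{X^{s_d}}.
\]
Charge conjugation commutes with $\mathcal U_m(t)$ and with real even Fourier multipliers, so it is an isometry of $X^s$. Hence the estimate covers all the terms in (ii).

The contraction argument of \cite[Section 6]{CH} then gives global scattering solutions for small data in $\mathcal H$, Lipschitz dependence, and persistence of $X^3$ regularity. For $f\in C_c^\infty$ the solution is therefore continuous with values in $\dot H^{s_d}\cap\dot H^3\subset\A$, and it coincides with the smooth solution. Negative times are treated in the same way.
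\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:range}]
For $s\le s_*$ apply Theorem \ref{thm:infl}. Let $s>s_*$, and let $k$ be the degree of $F$. The Strichartz estimates give
\[
\|e^{-t\alpha\cdot\nabla}f\|_{L^q([-1,1],L^\infty)}\lesssim\|f\|_{H^s}
\]
for some $q>2$ if $d=3$ and some $q>4$ if $d=2$. In both cases $q>k-1$. Together with the product estimate $\|uv\|_{H^s}\lesssim\|u\|_{H^s}\|v\|_{L^\infty}+\|u\|_{L^\infty}\|v\|_{H^s}$, this yields a contraction in $C_tH^s\cap L^q_tL^\infty$ on a short time interval.
\end{proof}

\section{Proof of Theorem \ref{thm:blow}}\label{sec:blow}

Take $\omega=e_1$ in \eqref{eq:nondeg}, and let $g(v)=i\pi_+\gamma^0F(v)$ on $V_+$. Then $g(v)$ is orthogonal to $v$, and $|g(v)|\ge c_0|v|^3$ for some $c_0>0$. By \eqref{eq:off}, the coefficient in \eqref{eq:M} is a homogeneous quadratic function of $Z$. We first describe one stage of the construction at unit scale.

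\begin{lemma}\label{lem:stage}
There are $K,\delta>0$ and a real $\beta\in C_c^\infty((0,K))$ with the following property. Let $v\in V_+$ be a unit vector, and let $Y_0\in C([0,K],\C^N)$ satisfy $\sup|Y_0|\le\delta$. Then $\p_\sigma Y_\sigma=\beta M_{Y_\sigma}v$ has a solution in $C([0,K],\C^N)$ for $0\le\sigma\le1$, and
\[
|M_{Y_1}(K)v|\ge5,\qquad\sup|Y_1|\ge\tfrac12.
\]
\end{lemma}

\begin{proof}
Let $K=3/c_0$, and let $\Phi$ be the flow of $g$. For $\beta\equiv1$ and $Y_0=0$ the solution is $Y_\sigma(\tau)=\Phi_\tau(\sigma v)$. In this case $|Y_1|\equiv1$, and \eqref{eq:scal} gives
\[
|M_{Y_1}(K)v|=\big|\Phi_K(v)+2Kg(\Phi_K(v))\big|\ge2Kc_0=6.
\]

Since the coefficient in \eqref{eq:M} is quadratic, $Y\mapsto M_Y$ is Lipschitz from bounded subsets of $L^2(0,K)$ to continuous functions with the uniform norm. We may therefore regard the equation as an ODE in $L^2(0,K)$. Its solution depends continuously on $\beta,Y_0\in L^2(0,K)$, uniformly in $v$. It suffices to take $\beta$ close to $1$ in $L^2(0,K)$ and $\delta$ small. The equation shows that $\sigma\mapsto Y_\sigma$ is then also $C^1$ with values in $C([0,K],\C^N)$.
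\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:blow}]
Let
\[
L_n=2^nL_0,\qquad t_0=0,\qquad t_{n+1}=t_n+KL_n^{-2},\qquad T=\lim_{n\to\infty} t_n,
\]
where $L_0$ is so large that $T<\eps$ and $\delta L_0\ge1$. Fix a unit vector $a_0\in V_+$. We construct smooth solutions $\psi^n$ on the whole interval $I=[0,T]$, starting from $\psi^0=0$. Their traces $Z^n$ and the vectors $w_n=M_{Z^n}(t_n)a_0$ will satisfy
\begin{equation}\label{eq:ind}
|w_n|\ge4^n,\qquad|Z^n|\le1-2^{-n}\ \text{ on }[t_n,T].
\end{equation}

\emph{Step 1: the inductive step.} Given $\psi^n$, consider \eqref{eq:steer} with $Z_0=Z^n$, with the time profile $\beta_n(t)=\beta(L_n^2(t-t_n))$, and with the vector $a=L_na_0/|w_n|$. Note that $\|\beta_n\|_\A=\|\beta\|_\A$ and $|a|\le2^{-n}L_0$.

The equation does not change $Z_\sigma$ outside $[t_n,t_{n+1}]$. In particular $M_{Z_\sigma}(t_n)a=L_nv$, where $v=w_n/|w_n|$. On $[t_n,t_{n+1}]$, the substitution $Z_\sigma(t)=L_nY_\sigma(L_n^2(t-t_n))$ gives the equation of Lemma \ref{lem:stage}, with $|Y_0|\le L_n^{-1}\le\delta$. Hence $Z_\sigma$ exists for $0\le\sigma\le1$, and
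\[
|M_{Z_1}(t_{n+1})a_0|\ge5|w_n|,\qquad\sup_{[t_n,t_{n+1}]}|Z_1|\ge L_n/2.
\]

Apply Proposition \ref{prop:steer} with a sufficiently small error. To the resulting solution apply Lemma \ref{lem:amp}, at time $t_{n+1}$, with size $2^{-n-2}\eps$ and with $\Lambda$ sufficiently large. This defines $\psi^{n+1}$. Its trace is as close to $Z_1$ as we wish. Thus we can ensure \eqref{eq:ind} for $n+1$, as well as the following properties:
\begin{enumerate}[(a)]
\item $\|\psi^{n+1}(0)-\psi^n(0)\|_{H^s}\le2^{-n-1}\eps$;
\item $|Z^{n+1}-Z^n|\le2^{-n}$ on $[0,t_n]$, and $\sup_{[t_n,t_{n+1}]}|Z^{n+1}|\ge L_n/4$;
\item $\|\psi^{n+1}(t)-\psi^n(t)\|_\A\le2^{-n}\big(L_0\|\beta\|_\A\|M_{Z^n}(t)\|+1\big)$ for $0\le t\le t_n$;
\item $\|\psi^{n+1}(t_{n+1})\|_{\dot H^s}>2^{n-2}\eps$.
\end{enumerate}
Here (c) follows from \eqref{eq:Acost}, since $Z_\sigma=Z^n$ on $[0,t_n]$. For (d) we used $\frac13\cdot2^{-n-2}\eps\cdot4^{n+1}>2^{n-2}\eps$.

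We can also make $\sup_I\|\psi^{n+1}-\psi^n\|_{L^2}$ as small as we wish. The $\dot H^s$ norm is lower semicontinuous on $L^2$, so the inequality in (d) persists on a closed $L^2$ ball of some radius $r_n>0$ around $\psi^{n+1}(t_{n+1})$. We require that
\begin{equation}\label{eq:keep}
\sup_I\|\psi^{n+1}-\psi^n\|_{L^2}\le2^{-n}r_k\qquad\text{for all }k<n.
\end{equation}

\emph{Step 2: the limit.} Fix $k$. By (b), the traces $Z^n$ are uniformly bounded on $[0,t_k]$, and hence so are the maps $M_{Z^n}$. By (c), the sequence $\psi^n$ converges in $C([0,t_k],\A)$. The limit $\psi\in C([0,T),\A)$ solves \eqref{eq:cd}. By (a), its data $f$ satisfy $\|f\|_{H^s}\le\eps$, and they are supported in the closed unit ball. Persistence of regularity gives $\psi\in C([0,T),H^s)$.

By (d) and \eqref{eq:keep},
\[
\|\psi(t_{n+1})\|_{\dot H^s}>2^{n-2}\eps\to\infty.
\]
By (b), there is a time $t\in[t_n,t_{n+1}]$ with $|\psi(t,te_1)|\ge L_n/4-1$. At this time $T-t\ge T-t_{n+1}=\frac13KL_n^{-2}$. Letting $n\to\infty$ gives the lower bound in $L^\infty$.
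\end{proof}

\end{document}
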